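\documentclass[a4paper, reqno, 10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem*{corthma}{Corollary to Theorem A}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\BB}{\mathbb{B}}

\title[Emerton's integrality conditions]{Emerton's integrality conditions for $\GL_2(D)$\\ in arbitrary ramification and weight}
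\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a central division algebra over a finite extension $F$ of $\Qp$. We prove that Emerton's necessary conditions are sufficient for the integrality of every irreducible locally algebraic representation of $\GL_2(D)$ whose smooth part is not a Speh representation. No restriction is placed on the ramification or on the weight, and the Breuil--Schneider conjecture for $\GL_2(F)$ follows for every $F$. The method also applies to all irreducible locally algebraic principal series of $\GL_3(F)$. For infinite-dimensional Speh representations we show that the conditions are not sufficient, contrary to an expectation of Nadimpalli and Sheth.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\Qp$ with residue field $\mathbb{F}_q$ and uniformizer $\varpi_F$, and let $E$ be a sufficiently large finite extension of $F$ with valuation ring $\cO$. Let $G$ be the group of $F$-points of a connected reductive group, and let $\pi=\pi_{sm}\otimes W$ be a locally algebraic representation of $G$ over $E$, with $\pi_{sm}$ smooth and $W$ irreducible algebraic. One says that $\pi$ is \emph{integral} if it contains a $G$-stable lattice or, equivalently, if it carries a $G$-invariant norm.

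Emerton \cite[Lemma 4.4.2]{eme06} found a necessary condition. Let $P=M_PN_P$ be a parabolic subgroup with modulus character $\delta_P$, and let $Z(M_P)^+$ be the monoid of central elements of $M_P$ that conjugate a fixed compact open subgroup of $N_P$ into itself. If $\pi$ is integral, then for every $P$ and every character $\chi:Z(M_P)\to\overline{E}^\times$ occurring in $(\pi_{sm})_{N_P}\otimes W^{N_P}$,
\begin{equation}\label{EC}
|(\delta_P^{-1}\chi)(z)|\le 1\quad\text{for all } z\in Z(M_P)^+.
\end{equation}
For $P=G$ this says that the central character is unitary. The converse is expected for generic $\pi_{sm}$, and for $\GL_n(F)$ it is the content of the Breuil--Schneider conjecture \cite{bs07,hu09}.

Sorensen \cite{sor13} proved the converse when $\pi_{sm}$ is essentially square-integrable. For principal series of $\GL_2(\Qp)$ it comes from the $p$-adic Langlands correspondence \cite{bb10,pas09}. For other $F$, local methods have reached unramified principal series of $\GL_2(F)$ with restricted weights \cite{di13,akds,ass21,gp26}, tamely ramified ones with trivial $W$ \cite{vig08,akds}, and some unramified principal series of split groups \cite{gk14}. Patching produces invariant norms for parameters lying on automorphic components of deformation rings \cite{ceg,pyv21}. Its reach therefore depends on automorphy lifting theorems; see \cite{bll26} for recent progress in dimension three and minimal weight.

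Our starting point is the work of Nadimpalli and Sheth \cite{ns} on $G=\GL_2(D)$, where $D$ is a central division algebra over $F$ of dimension $d^2$. Let $B=TN$ be the upper triangular parabolic subgroup, let $\tau_1,\tau_2$ be irreducible smooth representations of $D^\times$, and let $c_W$ be the scalar by which $\mathrm{diag}(\varpi_F,1)$ acts on $W^N$. For $\pi=\Ind_B^G(\tau_1\otimes\tau_2)\otimes W$ (unnormalized induction), condition \eqref{EC} says that the central character of $\pi$ is unitary and that
\[
q^{d^2}\omega_{\tau_1}(\varpi_F)\,c_W\in\cO,\qquad \omega_{\tau_2}(\varpi_F)\,c_W\in\cO .
\]
The main theorem of \cite{ns} is that this suffices when $\tau_1,\tau_2$ are tamely ramified and $W$ is trivial. Recall that a reducible principal series has two constituents, a Steinberg representation $\St(\tau)$ and a Speh representation $\Sp(\tau)$. Our first result removes both hypotheses, provided that $\Sp(\tau)$ is not a subrepresentation.

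\begin{theorema}[Theorem \ref{thmA}]
Let $G=\GL_2(D)$, and let $\pi_{sm}$ be an irreducible smooth representation or a principal series. Assume that $\pi_{sm}$ has no Speh subrepresentation. Then, for every $W$, the representation $\pi_{sm}\otimes W$ is integral if and only if it satisfies \eqref{EC}.
\end{theorema}

\begin{corthma}
The Breuil--Schneider conjecture \cite[Conjecture 4.3]{bs07} holds for $\GL_2(F)$, for every finite extension $F$ of $\Qp$.
\end{corthma}

The argument is not tied to trees. The \emph{corank} of a parabolic subgroup $P$ is the split rank of $Z(M_P)/Z(G)$.

\begin{theoremb}[Theorem \ref{thmB}]
Let $\pi_{sm}$ be irreducible and parabolically induced from a supercuspidal representation of $M_P$. Assume one of the following:
\begin{enumerate}
\item $G$ is arbitrary and $P$ has corank one;
\item $G=\GL_n(F)$ and $P$ has corank two;
\item $G$ is split of semisimple rank two and $P$ is a Borel subgroup.
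\end{enumerate}
Then, for every $W$, the representation $\pi_{sm}\otimes W$ is integral if and only if it satisfies \eqref{EC}.
\end{theoremb}

In particular, this settles the question for the irreducible principal series of $\GL_3(F)$, $\mathrm{GSp}_4(F)$ and $\mathrm{G}_2(F)$ in all weights.

It remains to consider $\Sp(\tau)\otimes W$, for which \eqref{EC} reduces to the unitarity of the central character. If $\dim\tau>1$, then $\Sp(\tau)$ is infinite-dimensional and generic. In \cite{ns} it is shown that $\Sp(\tau)\otimes\Sym^1E^4\otimes\det^{-1/4}$ is integral for quaternionic $D$ and tamely ramified $\tau$ of dimension $2$, and it is suggested that \eqref{EC} suffices for all infinite-dimensional irreducible locally algebraic representations of $\GL_2(D)$. This is false, so the exception in Theorem A cannot be removed.

\begin{theoremc}[Theorem \ref{thmC}]
Let $D$ be quaternionic with $q\ge5$, and let $\tau$ be tamely ramified of dimension $2$ with unitary central character. For all sufficiently large $k$, the representation $\Sp(\tau)\otimes\Sym^kE^4\otimes\det^{-k/4}$ satisfies \eqref{EC} but is not integral.
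\end{theoremc}

The proofs of Theorems A and B construct no explicit lattice. In corank one, $\pi$ is the cokernel of an endomorphism $\partial$ of a direct summand of a compact induction. If $\pi$ has no invariant seminorm, then $\partial$ becomes surjective after $p$-adic completion. The completion is a finite projective module over the completed group algebra of a cocompact lattice, and residual finiteness of the lattice forces $\partial$ to be bijective. Bijectivity, unlike surjectivity, passes to invariants under a compact open subgroup, and there it contradicts \eqref{EC}. In corank two we need in addition a duality and the vanishing of a first cohomology group.

Several ingredients have precedents. The interpretation of \eqref{EC} as continuity of a Hecke module is due to Schneider--Teitelbaum \cite{st06} and Dat \cite{dat09}. Arithmetic quotients are used to construct norms in \cite{sor13} and mod $p$ representations in \cite{hkv20}. Hu \cite{hu21} deduces the integrality of locally algebraic Steinberg representations from a strict inequality of dimensions, and principal series are the case of equality. For that case we use the classical proof of Kaplansky's direct finiteness for residually finite groups. Theorem C is proved by a Wronskian argument of the kind used in diophantine approximation.

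We do not treat corank three or more. We also do not determine exactly which $\Sp(\tau)\otimes W$ are integral; in particular, we leave open the case of wildly ramified $\tau$ and trivial $W$.

\medskip
\noindent{\it Organization}: In \S\ref{s2} we prove an integrality criterion in terms of projective presentations. Theorems A and B are deduced from it in \S\ref{s3}. Theorem C is proved in \S\ref{s4}, which is independent of the other two sections.

\medskip
\noindent{\bf Notation and convention}:
The absolute value $|\cdot|$ on $\overline{E}$ satisfies $|p|=p^{-1}$, and $\varpi$ is a uniformizer of $E$. Seminorms are ultrametric. All representations to which we apply the word ``integral'' have countable dimension. For them, integrality is equivalent to the existence of a spanning $\cO G$-submodule containing no $E$-line, and it is unaffected by finite extensions of $E$. We make such extensions freely, and ``irreducible'' means absolutely irreducible. Results on smooth complex representations are used through an isomorphism $\overline{E}\cong\mathbb{C}$. Normalized parabolic induction is written $i_P^G$, and $\overline{P}$ is the parabolic subgroup opposite to $P$.

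The letter $W$ always denotes an irreducible algebraic representation of the restriction of scalars of $G$ to $\Qp$, so all embeddings of $F$ may intervene. It remains irreducible under the Lie algebra and under every open subgroup. Hence every subrepresentation of $\pi_{sm}\otimes W$ has the form $V\otimes W$ with $V\subseteq\pi_{sm}$. Since the null space of an invariant seminorm is a subrepresentation, a non-zero invariant seminorm on $\pi_{sm}\otimes W$ is a norm when $\pi_{sm}$ is irreducible.

\section{Completed compact inductions and an integrality criterion}\label{s2}

In this section $G$ is the group of $\Qp$-points of a connected \emph{semisimple} group over $\Qp$. Fix a minimal parabolic subgroup $B=TN$, and let $S\subseteq T$ be the maximal split torus. Let $S^+$ be the finitely generated monoid of elements $\xi(p)$, where $\xi$ is a dominant cocharacter of $S$. Thus $|\alpha(a)|\le1$ for $a\in S^+$ and every positive root $\alpha$. By the Cartan decomposition, $G=\Omega S^+\Omega$ for some compact set $\Omega$.

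Call a compact open subgroup $K$ \emph{good} if it has an Iwahori factorization with respect to all standard parabolic subgroups, with $a(K\cap N)a^{-1}\subseteq K$ and $a^{-1}(K\cap\overline{N})a\subseteq K$ for $a\in S^+$. Good subgroups form a basis of neighbourhoods of $1$ \cite[Proposition 1.4.4]{cas}. Given a good $K$, we fix a good $K'\subseteq K$ such that
\begin{equation}\label{Kprime}
hK'h^{-1}\subseteq K\quad\text{and}\quad h^{-1}K'h\subseteq K\qquad\text{for all }h\in\Omega .
\end{equation}
Write $W=\bigoplus_\mu W_\mu$ for the decomposition into $S$-weights, and $\mu_0$ for the highest weight. Then $W_{\mu_0}=W^N$ is irreducible under $\Lie\,T$ and generates $W$ under $\Lie\,\overline{N}$.

Choose a $K$-invariant norm on $W$ with values in $|E|$, and give $\End(W)$ the operator norm. The representation $E[G/K]\otimes W$ has the $G$-invariant norm
\[
\Big\|\sum_{gK}[gK]\otimes w_{gK}\Big\|=\max_{gK}\|g^{-1}w_{gK}\|.
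\]
Its unit ball is finitely generated over $\cO G$. Hence every $G$-map from it to a space with an invariant norm is continuous.

A finitely generated projective smooth representation $X$ is a direct summand of $E[G/K]^m$ for every sufficiently small $K$ and some $m$. We write $\widehat{X}_W$ for the completion of $X\otimes W$ in the induced topology. This topology is defined by any finitely generated spanning $\cO G$-submodule, so $X\mapsto\widehat{X}_W$ is a well-defined additive functor.

\begin{lemma}\label{surj}
Let $X_1\xrightarrow{\partial}X_0\to V\to0$ be exact, with $X_0,X_1$ finitely generated projective. If $V\otimes W$ has no non-zero invariant seminorm, then $\widehat{X}_{1,W}\to\widehat{X}_{0,W}$ is surjective.
\end{lemma}

\begin{proof}
Let $L_i\subseteq X_i\otimes W$ be a finitely generated spanning $\cO G$-submodule. The gauge of the image of $L_0$ in $V\otimes W$ is an invariant seminorm, so this image is all of $V\otimes W$. Thus each of the finitely many generators of $L_0$ lies in $\varpi L_0+\partial(X_1\otimes W)$. It follows that $L_0\subseteq\varpi L_0+\partial(\varpi^{-c}L_1)$ for some $c$. Successive approximation gives the claim.
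\end{proof}

The next lemma is the only place where \eqref{EC} is used. We embed $X^K$ in $\Hom_K(W,\widehat{X}_W)$ by $x\mapsto(w\mapsto x\otimes w)$.

\begin{lemma}\label{hecke}
Let $K$ be good and let $X$ be a direct summand of $E[G/K]^m$. Then $X^K$ is dense in $\Hom_K(W,\widehat{X}_W)$. If $V$ is admissible and $V\otimes W$ satisfies \eqref{EC}, then for every $G$-map $X\to V$, the induced map $X^K\to V^K$ extends continuously to $\Hom_K(W,\widehat{X}_W)$.
\end{lemma}

\begin{proof}
We may take $X=E[G/K]$. A linear map $W\to\widehat{X}_W$ is a family $(\varphi_{gK})$ in $\End(W)$ with $\|g^{-1}\varphi_{gK}\|\to0$. It is $K$-equivariant if and only if $\varphi_{kgK}=k\varphi_{gK}k^{-1}$ for all $k\in K$. In that case $\varphi_{gK}$ commutes with the open subgroup $K\cap gKg^{-1}$, so it is a scalar $c_g$, which depends only on $KgK$. Therefore
\[
\Hom_K(W,\widehat{X}_W)=\Big\{\sum_{KgK}c_g\mathbf{1}_{KgK}\ :\ |c_g|\,\|g^{-1}\|\to0\Big\},
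\]
with norm $\max|c_g|\,\|g^{-1}\|$. This proves density. Let $[KgK]$ denote the operator $v\mapsto\sum_{g'K\subseteq KgK}g'v$ on the finite-dimensional space $V^K$. It remains to find $C$ such that
\begin{equation}\label{heckebound}
\|[KgK]\|\le C\|g^{-1}\|\qquad\text{for all }g\in G.
\end{equation}

First let $g=a\in S^+$. The map $a\mapsto[KaK]$ is multiplicative on $S^+$ \cite[Lemma 4.1.5]{cas}. Let $P$ be the standard parabolic subgroup such that $a$ is central in $M_P$ and strictly contracts $N_P$, and put $N_0=K\cap N_P$. For $v\in V^K$ we have
\[
[KaK]^jv=a^j\sum_{n\in a^{-j}N_0a^j/N_0}nv .
\]
Suppose that $v\in V^K\otimes\overline{E}$ is an eigenvector with eigenvalue $c\ne0$. If its image in the Jacquet module $V_{N_P}\otimes\overline{E}$ were zero, the sum would vanish for large $j$. So the image is non-zero, and it is an eigenvector of $a$ with eigenvalue $\delta_P(a)c$. As $V_{N_P}$ is admissible, this is the value at $a$ of a character of $Z(M_P)$ occurring in it. The element $a$ acts on $W^{N_P}$ by $\mu_0(a)$, and a power of $a$ lies in $Z(M_P)^+$. Hence \eqref{EC} gives $|\mu_0(a)c|\le1$.

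Thus $\mu_0(a)[KaK]$ has integral characteristic polynomial, and so its powers are bounded. Since $S^+$ is a finitely generated commutative monoid, the operators $\mu_0(a)[KaK]$ are bounded uniformly in $a$. As $|\mu_0(a)|^{-1}\le\|a^{-1}\|$, this proves \eqref{heckebound} on $S^+$. The same holds for $K'$.

Now let $g=hah'$ with $h,h'\in\Omega$ and $a\in S^+$, and let $e_K$ be the projector onto $V^K$. By \eqref{Kprime} we have $e_Kh=e_Khe_{K'}$ and $h'V^K\subseteq V^{K'}$. Hence, on $V^K$,
\[
[KgK]=\frac{[K:K\cap gKg^{-1}]}{[K':K'\cap aK'a^{-1}]}\;e_Kh\,[K'aK']\,h'.
\]
The group $K\cap gKg^{-1}$ contains $h(K'\cap aK'a^{-1})h^{-1}$ with index at most $[K:K']^2$, so the fraction takes finitely many values. The maps $e_Kh:V^{K'}\to V^K$ and $h':V^K\to V^{K'}$ also range over finite sets. Finally, $\|a^{-1}\|=\|h'g^{-1}h\|$ is bounded by a constant times $\|g^{-1}\|$. This proves \eqref{heckebound}.
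\end{proof}

The following lemma is needed only in corank two. Cohomology is continuous cohomology.

\begin{lemma}\label{H1}
Let $K$ be good and let $X$ be a direct summand of $E[G/K]^m$. Then
\[
H^1(K,\Hom(W,\widehat{X}_W))=0.
\]
\end{lemma}

\begin{proof}
Again take $X=E[G/K]$. Put $K_g=K\cap gKg^{-1}$ and $L_g=\{\varphi\in\End(W):\|g^{-1}\varphi\|\le1\}$. The unit ball of $\Hom(W,\widehat{X}_W)$ is the completed direct sum of the modules $\Ind_{K_g}^KL_g$ over $g\in K\backslash G/K$. The components of a continuous cocycle tend to $0$ uniformly on $K$. By Shapiro's lemma, it therefore suffices to find one power of $\varpi$ that kills all the groups $H^1(K_g,L_g)$.

Lazard's comparison with Lie algebra cohomology \cite[V.2.4.10]{laz65} and Whitehead's lemma give $H^1(K_g,\End(W))=0$. So we must show the following, with a constant $c$ independent of $g$:
\[
\text{if }k\varphi k^{-1}-\varphi\in L_g\text{ for all }k\in K_g,\text{ then }\varphi\in E\cdot\mathrm{id}+\varpi^{-c}L_g .
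\]
Below, implied constants are independent of $g$ and $\varphi$. Write $g=hah'$ as before and put $\psi=h^{-1}\varphi h$. The group $K'\cap\overline{B}$ lies in $K'\cap aK'a^{-1}\subseteq h^{-1}K_gh$. Hence $\|a^{-1}(k\psi k^{-1}-\psi)\|=O(1)$ for $k\in K'\cap\overline{B}$, and we want a scalar $s$ with $\|a^{-1}(\psi-s)\|=O(1)$.

The linear span of the operators $\mathrm{Ad}(k)-1$ on $\End(W)$, for $k\in K'\cap\overline{B}$, is finite-dimensional and hence closed. So it contains $\mathrm{ad}(Y)$ for every $Y\in\Lie\,\overline{B}$. Thus, for each fixed $Y\in\Lie\,\overline{B}$,
\begin{equation}\label{comm}
\|a^{-1}[Y,\psi]\|=O(1).
\end{equation}
Let $\psi_{\mu,\nu}:W_\nu\to W_\mu$ be the blocks of $\psi$. Taking $Y\in\Lie\,S$ in \eqref{comm} gives $\psi_{\mu,\nu}=O(|\mu(a)|)$ for $\mu\neq\nu$. Next take $Y$ in a basis of $\Lie\,T$. The linear map sending $f\in\End(W_{\mu_0})$ to its commutators with this basis has only the scalars in its kernel. So, after subtracting a scalar from $\psi$, we have $\psi_{\mu_0,\mu_0}=O(|\mu_0(a)|)$.

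Finally, take $Y\in\Lie\,\overline{N}$ of weight $-\alpha$. Then \eqref{comm} gives
\[
\psi_{\mu,\mu}Y-Y\psi_{\mu+\alpha,\mu+\alpha}=O(|\mu(a)|)\quad\text{on }W_{\mu+\alpha}.
\]
For $\mu\ne\mu_0$, finitely many of the spaces $YW_{\mu+\alpha}$ span $W_\mu$, and $|(\mu+\alpha)(a)|\le|\mu(a)|$. Descending induction on $\mu$ therefore gives $\psi_{\mu,\mu}=O(|\mu(a)|)$ for all $\mu$. Hence $\|a^{-1}\psi\|=O(1)$.
\end{proof}

By Borel--Harder \cite{bh78}, $G$ has a discrete cocompact subgroup $\Gamma$. It is a finitely generated linear group in characteristic $0$. So it is residually finite by Malcev's theorem, and by Selberg's lemma we may assume that it is torsion-free. Let
\[
A=\Big\{\sum_{\gamma\in\Gamma}c_\gamma\gamma\ :\ c_\gamma\in E,\ c_\gamma\to0\Big\}
\]
be its completed group algebra. The group $\Gamma$ acts freely on $G/K$ with finitely many orbits $\Gamma g_iK$. If $(w_j)$ is an orthonormal basis of $W$, the vectors $[g_iK]\otimes g_iw_j$ form an $A$-basis of the completion of $E[G/K]\otimes W$. Hence $\widehat{X}_W$ is a finitely generated projective $A$-module for every finitely generated projective $X$, and $G$-maps induce $A$-linear maps.

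\begin{lemma}\label{finite}
If $Y$ and $H$ are finitely generated projective $A$-modules and $Y\cong Y\oplus H$, then $H=0$.
\end{lemma}

\begin{proof}
For each normal subgroup $\Gamma'\subseteq\Gamma$ of finite index, summation over cosets is a ring homomorphism $A\to E[\Gamma/\Gamma']$. These homomorphisms are jointly injective. Indeed, a non-zero element of $A$ has only finitely many coefficients of maximal absolute value, and some $\Gamma/\Gamma'$ separates the corresponding elements of $\Gamma$. Comparing dimensions gives $E[\Gamma/\Gamma']\otimes_AH=0$ for all $\Gamma'$. So an idempotent matrix over $A$ defining $H$ maps to zero over every $E[\Gamma/\Gamma']$, and is therefore zero.
\end{proof}

For $X$ finitely generated projective, put $X^*=\Hom_G(X,C_c^\infty(G,E))$, where $G$ acts through the second translation action. This is again finitely generated projective, and $(x,f)\mapsto f(x)(1)$ is an invariant pairing of $X$ with $X^*$. For $X=E[G/K]$ we have $X^*\cong E[G/K]$, and the cosets form a self-dual basis. The pairing induces a continuous pairing $\langle\,,\rangle$ of $\widehat{X}_W$ with $\widehat{X^*}_{W^\vee}$, and we obtain a functorial isomorphism
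\begin{equation}\label{dual}
\widehat{X^*}_{W^\vee}\xrightarrow{\ \sim\ }\Hom_A(\widehat{X}_W,A),\qquad u'\mapsto\Big(u\mapsto\sum_{\gamma}\langle\gamma^{-1}u,u'\rangle\gamma\Big).
\end{equation}
Indeed, for $X=E[G/K]$ this is clear in the $A$-basis above, and the general case follows by passing to summands.

\begin{proposition}\label{criterion}
Let $V\ne0$ be an admissible representation such that $V\otimes W$ satisfies \eqref{EC}. Suppose that there is a resolution
\[
0\to X_2\to X_1\to X_0\to V\to0
\]
by finitely generated projective representations with $X_1\cong X_0\oplus X_2$. Let $V^\dagger$ be the cokernel of $X_1^*\to X_2^*$. Then at least one of $V\otimes W$ and $V^\dagger\otimes W^\vee$ has a non-zero invariant seminorm. In particular, $V\otimes W$ has one if $X_2=0$.
\end{proposition}

\begin{proof}
Suppose that neither has one, and put $C_i=\widehat{X}_{i,W}$. By Lemma \ref{surj}, the map $C_1\to C_0$ is surjective, hence split over $A$. By Lemma \ref{surj} for $V^\dagger\otimes W^\vee$ and by \eqref{dual}, the map $\Hom_A(C_1,A)\to\Hom_A(C_2,A)$ is a split surjection. So $C_2\to C_1$ is a split injection of $A$-modules. If $H$ is the homology at $C_1$, we get
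\[
C_0\oplus C_2\cong C_1\cong C_0\oplus C_2\oplus H .
\]
Lemma \ref{finite} gives $H=0$. Thus $0\to C_2\to C_1\to C_0\to0$ is an exact sequence of Banach representations of $G$.

Choose a good $K$ such that $V^K\neq0$ and each $X_i$ is a summand of some $E[G/K]^m$. By Lemma \ref{H1}, the map $\Hom_K(W,C_1)\to\Hom_K(W,C_0)$ is surjective. By Lemma \ref{hecke}, the surjection $X_0^K\to V^K$ extends to a continuous map $\Hom_K(W,C_0)\to V^K$. The composite $\Hom_K(W,C_1)\to V^K$ is then continuous and surjective. But it vanishes on the dense subspace $X_1^K$. This contradicts $V^K\ne0$.
\end{proof}

\section{Integrality of locally algebraic principal series}\label{s3}

Now let $G$ be the group of $F$-points of any connected reductive group.

\begin{theorem}\label{seminorm}
Let $P=MN_P$ be a parabolic subgroup of corank $r\in\{1,2\}$, and let $\sigma$ be an irreducible supercuspidal representation of $M$. Suppose that $\pi=i_P^G(\sigma)\otimes W$ satisfies \eqref{EC}.
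\begin{enumerate}
\item If $r=1$, then $\pi$ has a non-zero invariant seminorm.
\item If $r=2$, then at least one of $\pi$ and $\pi^\dagger=i_{\overline{P}}^G(\sigma^\vee)\otimes W^\vee$ has a non-zero invariant seminorm.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $G_1$ be the group of $F$-points of the derived group. The subgroup $Z(G)G_1$ has finite index in $G$, and both $\pi$ and $\pi^\dagger$ have unitary central character. So a non-zero $G_1$-invariant seminorm has only finitely many $G$-translates, and their maximum is $G$-invariant. As $G=PG_1$, the restriction of $i_P^G(\sigma)$ to $G_1$ is induced from $\sigma|_{M\cap G_1}$, which is a finite sum of irreducible supercuspidal representations. The corank, the irreducibility of $W$ and condition \eqref{EC} are preserved by this restriction. After restriction of scalars to $\Qp$, we may therefore assume that $G$ is as in \S\ref{s2}, if we allow $\sigma$ to be such a finite sum.

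Let $M^0\subseteq M$ be the subgroup generated by the compact subgroups. Then $M/M^0\cong\mathbb{Z}^r$, and we write $R=E[M/M^0]=E[x_1^{\pm1},\dots,x_r^{\pm1}]$. The representation $\sigma\otimes R\cong\text{c-Ind}_{M^0}^M(\sigma|_{M^0})$ is finitely generated projective. By Bernstein's theorems, parabolic induction preserves finite generation and projectivity \cite{ber}, \cite[Chapter VI]{ren10}. So $X=i_P^G(\sigma\otimes R)$ is finitely generated projective. (A splitting of a surjection $E[G/K]^m\to X$ over $\overline{E}$ is defined over a finite extension of $E$.)

The Koszul complex of $x_1-1,\dots,x_r-1$ on $\sigma\otimes R$ resolves $\sigma$. Inducing it gives a resolution of $V=i_P^G(\sigma)$, namely
\[
0\to X\to X\to V\to0\quad(r=1),\qquad 0\to X\to X^2\to X\to V\to0\quad(r=2).
\]
For $r=1$ we apply Proposition \ref{criterion} with $X_2=0$. For $r=2$ we apply it with $V^\dagger=\mathrm{Ext}^2_G(V,C_c^\infty(G,E))$. Cohomological duality sends $\sigma$ to $\sigma^\vee$, placed in degree $r$, and exchanges $i_P^G$ with $i_{\overline{P}}^G$ \cite[Theorem 31]{ber}; see also \cite[\S III.3]{ss97}. Hence $V^\dagger\cong i_{\overline{P}}^G(\sigma^\vee)$.
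\end{proof}

\begin{theorem}\label{thmB}
In each of the three cases of Theorem B, if $\pi=i_P^G(\sigma)\otimes W$ satisfies \eqref{EC}, then it has a non-zero invariant seminorm. If moreover $i_P^G(\sigma)$ is irreducible, then $\pi$ is integral.
\end{theorem}

\begin{proof}
Case (1) is Theorem \ref{seminorm}(1). In case (2), take $P$ standard and let $\vartheta(g)={}^tg^{-1}$. This automorphism preserves $M$ and exchanges $P$ with $\overline{P}$. It twists $W$ into $W^\vee$, and it twists $\sigma$ into $\sigma^\vee$ by the theorem of Gelfand--Kazhdan \cite{gk75}. In case (3), a Chevalley involution has the same properties, since it acts on the split torus $M$ by inversion. In both cases $\pi^\dagger$ is the twist of $\pi$ by an automorphism of $G$. So one of them has a non-zero invariant seminorm if and only if the other does, and Theorem \ref{seminorm}(2) applies.
\end{proof}

For the rest of this section $G=\GL_2(D)$. An irreducible smooth representation of $G$ is supercuspidal, an irreducible principal series, a Steinberg representation or a Speh representation. A reducible principal series is a non-split extension whose constituents are $\St(\tau)$ and $\Sp(\tau)$ for some $\tau$ \cite{tad90}. We use Sorensen's theorem \cite[Theorem B]{sor13}: if $\pi_{sm}$ is essentially square-integrable and $\pi_{sm}\otimes W$ has unitary central character, then $\pi_{sm}\otimes W$ is integral. It applies to supercuspidal and Steinberg representations.

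\begin{lemma}\label{ext}
Let $\pi_{sm}$ be a representation of $G$ of finite length with a central character, and let $0\to\pi'\to\pi_{sm}\otimes W\to\pi''\to0$ be exact. If $\pi'$ and $\pi''$ are integral, then so is $\pi_{sm}\otimes W$.
\end{lemma}

\begin{proof}
We use Vign\'eras' description of lattices by diagrams \cite[Corollary 0.2]{vig08}, \cite[\S2]{ns}. Let $\mathfrak{K}_0$ and $\mathfrak{K}_1$ be the stabilizers of a vertex and of an adjacent edge in the tree of $G$. By \cite[Theorem II.3.1]{ss97}, tensored with $W$, we have $\pi''=H_0(V_1\hookrightarrow V_0)$ for finite-dimensional $\mathfrak{K}_i$-stable subspaces $V_1\subseteq V_0\subseteq\pi''$. Let $M_i$ be the intersection of $V_i$ with the unit ball of an invariant norm. The map $V_1/M_1\to V_0/M_0$ is injective, so the corresponding coefficient system on the tree has no $H_1$. Hence
\[
L''=H_0(M_1\hookrightarrow M_0)=\mathrm{coker}\big(\text{c-Ind}_{\mathfrak{K}_1}^GM_1\xrightarrow{\partial}\text{c-Ind}_{\mathfrak{K}_0}^GM_0\big)
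\]
embeds in $\pi''$ as a bounded spanning submodule. Here $M_1$ is twisted by the orientation character.

The group $\mathfrak{K}_0$ is compact modulo the center, and the central character is unitary. So there is a $\mathfrak{K}_0$-stable finite $\cO$-submodule $\widetilde{M}_0\subseteq\pi_{sm}\otimes W$ mapping onto $M_0$. Let $L$ be the $\cO G$-module it generates. The kernel of $\text{c-Ind}_{\mathfrak{K}_0}^G\widetilde{M}_0\to L''$ is generated over $\cO G$ by $\widetilde{M}_0\cap\pi'$ and by lifts of the boundaries of a basis of $M_1$. Its image $L\cap\pi'$ is thus finitely generated over $\cO G$, and therefore bounded in $\pi'$. If $L'$ is the unit ball of $\pi'$, then $L+L'$ spans $\pi_{sm}\otimes W$, meets $\pi'$ in a bounded set, and maps onto $L''$. So it contains no line.
\end{proof}

\begin{theorem}\label{thmA}
Let $\pi_{sm}$ be an irreducible smooth representation or a principal series of $\GL_2(D)$, and let $\pi=\pi_{sm}\otimes W$.
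\begin{enumerate}
\item If $\pi_{sm}$ has no Speh subrepresentation, then $\pi$ is integral if and only if it satisfies \eqref{EC}.
\item If $\pi_{sm}$ contains $\Sp(\tau)$, then $\pi$ is integral if and only if $\Sp(\tau)\otimes W$ is integral.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Necessity is Emerton's result, so assume \eqref{EC}. Supercuspidal and Steinberg representations are covered by Sorensen's theorem. Let $\pi_{sm}$ be a principal series. Since $T=D^\times\times D^\times$ is compact modulo its center, its irreducible representations are supercuspidal. So $\pi$ has a non-zero invariant seminorm by Theorem \ref{seminorm}(1). If this is a norm, we are done. Otherwise $\pi_{sm}$ is reducible and the null space is $\St(\tau)\otimes W$. Then the quotient $\Sp(\tau)\otimes W$ is integral. As $\St(\tau)\otimes W$ is integral by Sorensen's theorem, Lemma \ref{ext} applies.

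(2) Subrepresentations of integral representations are integral. Conversely, if $\Sp(\tau)\otimes W$ is integral, then the central character is unitary, and we apply Sorensen's theorem and Lemma \ref{ext}.
\end{proof}

\begin{proof}[Proof of the Corollary to Theorem A]
The conjecture attaches a representation $\pi=\pi_{sm}\otimes W$ to a Weil--Deligne representation and a set of regular Hodge--Tate weights. It asserts that $\pi$ is integral if and only if there is an admissible filtered module with these invariants. By Hu \cite{hu09}, the latter condition is equivalent to \eqref{EC}. For $\GL_2(F)$, the representation $\pi_{sm}$ is either irreducible and infinite-dimensional, or a reducible principal series with a Steinberg subrepresentation. The Speh representations of $\GL_2(F)$ are the characters, so Theorem \ref{thmA}(1) applies in both cases.
\end{proof}

\section{Non-integrality of locally algebraic Speh representations}\label{s4}

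Let $D$ be quaternionic and $G=\GL_2(D)$. Put $Q=q^2$, and let $F_2\subseteq D$ be the unramified quadratic extension of $F$, with conjugation $\alpha\mapsto\bar\alpha$. Choose $\varpi_D$ with $\varpi_D^2=\varpi_F$ and $\varpi_D\alpha=\bar\alpha\varpi_D$. Assume that $E$ contains $F_2$ and a fourth root of $\varpi_F$, and put $\rho=|\varpi_F|^{1/2}<1$. We write $[\lambda]\in F_2$ for the Teichm\"uller lift of $\lambda\in\mathbb{F}_Q$. Embed $D$ in $\mathrm{M}_2(E)$ by
\[
\alpha\mapsto\begin{pmatrix}\alpha&0\\0&\bar\alpha\end{pmatrix},\qquad\varpi_D\mapsto\sqrt{\varpi_F}\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Then $G$ acts on $E^4$, with coordinates $(x_1,x_2;y_1,y_2)$. Let $K=\GL_2(\cO_D)$, let $K(1)$ be its first congruence subgroup, and let $I$ be the standard Iwahori subgroup. Put
\[
t=\begin{pmatrix}0&1\\ \varpi_D&0\end{pmatrix},\qquad n_\lambda=\begin{pmatrix}1&0\\ {[\lambda]}&1\end{pmatrix}\quad(\lambda\in\mathbb{F}_Q).
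\]
The unit polydisc $\BB\subseteq\overline{E}^4$ is stable under $K$. We have $t^2\BB=\sqrt{\varpi_F}\,\BB$, and
\[
\BB_\lambda:=n_\lambda t\BB=\big\{|x_1|,|x_2|\le1,\ |y_1-[\lambda]x_1|\le\rho,\ |y_2-[\lambda]^qx_2|\le\rho\big\}.
\]
For a form $f$ on $\overline{E}^4$ and a bounded set $\mathbb{X}$, write $|f|_{\mathbb{X}}=\sup_{\mathbb{X}}|f|$. Let $f^{a,b}$ be the part of $f$ of degree $a$ in $(x_1,y_1)$ and degree $b$ in $(x_2,y_2)$. This decomposition is preserved by $\GL_2(\cO_{F_2})$. For $\mathbb{X}=\BB$ or $\BB_\lambda$ we have $|f|_{\mathbb{X}}=\max_{a,b}|f^{a,b}|_{\mathbb{X}}$.

We need two estimates for polynomials. The first says that a form cannot be too small on all the $\BB_\lambda$.

\begin{lemma}\label{lower}
If $f$ is a form of degree $k$, then $\max_\lambda|f|_{\BB_\lambda}\ge\rho^{k/q}|f|_\BB$.
\end{lemma}

\begin{proof}
We may assume that $f=f^{a,b}$ and $|f|_\BB=1$. Let $\bar f(z_1,z_2)\neq0$ be the reduction of $f(1,1;z_1,z_2)$. If $\bar f$ has multiplicity $j$ at $(\lambda,\lambda^q)$, then the Taylor expansion at $([\lambda],[\lambda]^q)$ shows that $|f|_{\BB_\lambda}\ge\rho^j$. So it suffices to find $\lambda$ with $j\le k/q$.

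Write $\bar f=(z_2-z_1^q)^m\bar g$ with $m$ maximal. Then $qm\le a$, and $\bar g(z,z^q)$ is a non-zero polynomial of degree at most $(a-qm)+q(b-m)$. At some $\lambda\in\mathbb{F}_Q$ it vanishes to order at most $(a+qb-2qm)/q^2$. For this $\lambda$,
\[
j\le m+\frac{a+qb-2qm}{q^2}=\frac{a+qb+(q-2)qm}{q^2}\le\frac{(q-1)a+qb}{q^2}\le\frac kq.\qedhere
\]
\end{proof}

For $f\in E[z]$, let $|f|$ be the Gauss norm, and let $|f|_\lambda$ be the supremum of $|f(z)|$ on the disc $|z-[\lambda]|\le\rho$ in $\overline{E}$. We use the following theorem of Dwork and Robba \cite{dr80}, \cite[Theorem IV.3.1]{dgs94}. Let $\mathcal{F}\subseteq E[z]$ be a subspace of finite dimension $s\geq1$. For $m\ge0$, let $g_{m,j}\in E(z)$ be the rational functions such that
\[
f^{(m)}/m!=\sum_{j<s}g_{m,j}f^{(j)}\qquad\text{for all }f\in\mathcal{F}.
\]
Then their Gauss norms satisfy $|g_{m,j}|\le(m+1)^{s-1}$.

\begin{lemma}\label{upper}
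Let $U$ be an irreducible representation over $E$ of a finite group, of dimension $n\ge2$. Fix $u_0\in U\setminus\{0\}$ and, for each $\lambda\in\mathbb{F}_Q$, two linearly independent vectors $u_{\lambda,1},u_{\lambda,2}\in U$. There is a constant $C$ with the following property. Let $a\ge0$ and $\varepsilon>0$, and let $\mathcal{S}$ be a non-empty set of linear maps $\Psi:U\to E[z]_{\deg\le a}$ such that
\begin{enumerate}
\item $\|u\|:=\sup_{\Psi\in\mathcal{S}}|\Psi(u)|$ is finite and invariant under the group;
\item $|\Psi(u_{\lambda,i})|_\lambda\le\varepsilon$ for all $\Psi$, $\lambda$ and $i$.
\end{enumerate}
Then $\|u_0\|\le C(a+1)^C\rho^{-na/(2Q)}\varepsilon$.
\end{lemma}

\begin{proof}
Here $\ll$ and $\gg$ involve constants independent of $a$, $\varepsilon$ and $\mathcal{S}$. Put $H=\|u_0\|$; we may assume that $H>0$. Fix a basis $(b_l)$ of $U$, and let $|u|$ be the associated maximum norm. The group spans $\End(U)$, so (1) gives
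\[
H|u|\ll\|u\|\ll H|u|\qquad(u\in U).
\]
Consider the linear forms on $U$ obtained by taking the coefficient of some $z^m$ in some $\Psi(u)$. The supremum of their absolute values at $u$ is $\|u\|$. Choose $n$ of them, $\kappa_1,\dots,\kappa_n$, so that $|\det(\kappa_i(b_l))|$ is maximal. By Cramer's rule all the others are $\cO$-linear combinations of these. Thus $\max_i|\kappa_i(u)|\gg H|u|$, and so $|\det(\kappa_i(b_l))|\gg H^n$.

Say $\kappa_i$ comes from $\Psi_i$ and $m_i\le a$. Then $\det(\kappa_i(b_l))$ is the value at $0$ of the polynomial $\det\big(\Psi_i(b_l)^{(m_i)}/m_i!\big)_{i,l}$, whose Gauss norm is therefore $\gg H^n$. Apply the Dwork--Robba theorem to each space $\Psi_i(U)$ and expand the determinant by rows. We find $j_1,\dots,j_n<n$ such that $\Delta=\det\big(\Psi_i(b_l)^{(j_i)}\big)_{i,l}$ satisfies
\[
|\Delta|\gg(a+1)^{-n^2}H^n .
\]
The degree of $\Delta$ is at most $na$. After scaling $\Delta$ to have Gauss norm $1$, its reduction vanishes to order at most $na/Q$ at some $\lambda\in\mathbb{F}_Q$. For this $\lambda$ we have $|\Delta|_\lambda\ge\rho^{na/Q}|\Delta|$.

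On the other hand, up to a constant factor we may compute $\Delta$ in a fixed basis containing $u_{\lambda,1}$ and $u_{\lambda,2}$. By (2) and Cauchy's inequality $|f^{(j)}|_\lambda\le\rho^{-j}|f|_\lambda$, two columns are then $\ll\varepsilon$ on the disc, and the others are $\ll H$. Hence $|\Delta|_\lambda\ll\varepsilon^2H^{n-2}$. Comparing the two bounds gives $H^2\ll(a+1)^{n^2}\rho^{-na/Q}\varepsilon^2$.
\end{proof}

Let $\tau$ be an irreducible tamely ramified representation of $D^\times$ of dimension $2$ with unitary central character. Its restriction to $\cO_D^\times$ is $\theta\oplus\theta^q$ for a character $\theta\neq\theta^q$ of $\mathbb{F}_Q^\times$. By \cite[Lemma 4.5]{ns}, as a representation of $K/K(1)=\GL_2(\mathbb{F}_Q)$,
\[
\Sp(\tau)^{K(1)}=(\theta\circ\det)\oplus(\theta^q\circ\det)\oplus U,\qquad U=\Ind_I^K(\theta\otimes\theta^q).
\]
Here $U$ is irreducible of dimension $Q+1$. Let $e$ span the line $\theta\circ\det$, and put $u_1=te$ and $u_2=t^3e$. Since $t$ normalizes $I$ and its pro-$p$ radical, $u_1$ and $u_2$ are $K(1)$-fixed eigenvectors of $I$, with characters $\theta\otimes\theta^q$ and $\theta^q\otimes\theta$. These two distinct characters do not occur in the one-dimensional summands. So $u_1$ and $u_2$ are linearly independent vectors of $U$.

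We write $\det^{-k/4}$ for any unramified character of $G$ whose absolute value is $|\det|^{-k/4}$, the determinant being taken on $E^4$.

\begin{theorem}\label{thmC}
Assume that $q\ge5$. For every $k\geq0$, the irreducible representation
\[
\pi=\Sp(\tau)\otimes\Sym^kE^4\otimes{\det}^{-k/4}
\]
satisfies \eqref{EC}. For all sufficiently large $k$, it is not integral.
\end{theorem}

\begin{proof}
The central character of $\pi$ is unitary, and for Speh representations this implies \eqref{EC} by \cite[\S1]{ns}. Suppose that $\pi$ has an invariant norm, and let $\mathcal{B}$ be the unit ball of its continuous dual. For $\ell\in\mathcal{B}$ and $u\in\Sp(\tau)$, define a form of degree $k$ by $f_{\ell,u}(v)=\ell(u\otimes v^k)$. For a bounded set $\mathbb{X}\subseteq\overline{E}^4$, put
\[
\nu(u,\mathbb{X})=\sup_{\ell\in\mathcal{B}}|f_{\ell,u}|_{\mathbb{X}} .
\]
This is finite, and $m:=\nu(e,\BB)>0$ by the Hahn--Banach theorem. As $\mathcal{B}$ is $G$-stable,
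\begin{equation}\label{transf}
\nu(gu,g\mathbb{X})=|\det g|^{k/4}\,\nu(u,\mathbb{X})\qquad(g\in G).
\end{equation}
The factor is $1$ for $g\in K$ and $\rho^{k/2}$ for $g=t$. Since $t^2\BB=\sqrt{\varpi_F}\,\BB$ and the forms have degree $k$, we also get $\nu(t^2u,\BB)=\nu(u,\BB)$. We now bound $\nu(u_1,\BB)$ from both sides.

\medskip
\noindent{\bf Step 1}: As $n_\lambda e=e$, formula \eqref{transf} gives, for every $\lambda$,
\[
\nu(e,\BB_\lambda)=\nu(e,t\BB)=\rho^{k/2}\nu(t^{-1}e,\BB)=\rho^{k/2}\nu(u_1,\BB).
\]
Applying Lemma \ref{lower} to the forms $f_{\ell,e}$, we obtain
\begin{equation}\label{step1}
\nu(u_1,\BB)\ge\rho^{-k/2+k/q}\,m .
\end{equation}

\noindent{\bf Step 2}: Put $u_{\lambda,i}=n_\lambda u_i\in U$. Since $\nu(t^2e,\BB)=m$, formula \eqref{transf} gives
\[
\nu(u_{\lambda,i},\BB_\lambda)=\rho^{k/2}m\qquad(\lambda\in\mathbb{F}_Q,\ i=1,2).
\]
Fix $(a,b)$ with $a+b=k$, and assume first that $a\ge b$. Let $\mathcal{S}$ consist of the maps
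\[
u\mapsto\text{the coefficient of }x_2^{b-j}y_2^{j}\text{ in }f^{a,b}_{\ell,u}(1,x_2;z,y_2),\qquad \ell\in\mathcal{B},\ 0\le j\le b .
\]
The associated seminorm on $U$ is $\|u\|_{a,b}=\sup_\ell|f^{a,b}_{\ell,u}|_\BB$. It is invariant under $\GL_2(\cO_{F_2})$, which maps onto $K/K(1)$. The set $\BB_\lambda$ contains all points $(1,x_2;z,y_2)$ with $|z-[\lambda]|\le\rho$ and $|x_2|,|y_2|\le\rho$. So hypothesis (2) of Lemma \ref{upper} holds with $\varepsilon=\rho^{-b}\rho^{k/2}m$. Taking $n=Q+1$ and $u_0=u_1$ in that lemma, we get
\[
\|u_1\|_{a,b}\le C(k+1)^C\rho^{\,k/2-b-a(Q+1)/(2Q)}m=C(k+1)^C\rho^{-k/2+a(Q-1)/(2Q)}m,
\]
with $C$ independent of $k$. If $b\ge a$, we exchange the two pairs of variables and relabel $\lambda$ as $\lambda^q$, which gives the same bound with $b$ in place of $a$. As $\max(a,b)\ge k/2$ and $\nu(u_1,\BB)=\max_{a,b}\|u_1\|_{a,b}$, it follows that
\begin{equation}\label{step2}
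\nu(u_1,\BB)\le C(k+1)^C\rho^{-k/2+k(Q-1)/(4Q)}\,m .
\end{equation}

For $q\ge5$ we have $(Q-1)/(4Q)\ge6/25>1/q$. Since $\rho<1$ and $m>0$, the bounds \eqref{step1} and \eqref{step2} are incompatible for large $k$.
\end{proof}

By Theorem \ref{thmA}, the same weights separate the two reducible principal series with constituents $\St(\tau)$ and $\Sp(\tau)$. After tensoring with $\Sym^kE^4\otimes\det^{-k/4}$ for large $k$, the one containing $\St(\tau)$ is integral and the one containing $\Sp(\tau)$ is not.

\end{document}
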